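\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{hidelinks}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathrm N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\be}{\mathbf e}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gc}{\mathfrak c}
\newcommand{\gd}{\mathfrak d}
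\newcommand{\gf}{\mathfrak f}
\newcommand{\gl}{\mathfrak l}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gr}{\mathfrak r}
\newcommand{\gM}{\mathfrak M}
\newcommand{\ol}{\overline}
\newcommand{\half}{\tfrac12}
\numberwithin{equation}{section}

\begin{document}
\title[Special divisors of $p$-adic Hecke $L$-functions]
{On the special divisors of $p$-adic Hecke $L$-functions of totally
imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be a unitary Hecke character of a number field $F$ of degree
$n$, and let $p$ be any prime. We prove that $L(\frac12,\psi\chi)\neq0$
for infinitely many finite-order characters $\chi$ of any
$\Z_p^r$-extension of $F$ with $r\geq n/2$, unless $F$ is a CM field and
the extension is the anticyclotomic one. The proof counts algebraic
integers near a $p$-adic manifold. The global units force this manifold
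to be curved.

As a consequence, we determine all divisors of the form $\gamma-\zeta$ of
the $p$-adic $L$-functions of Katz and Kings--Sprang that interpolate
central values. If $F$ is not a CM field, there are none. If it is, they
occur exactly along the conjugate self-dual anticyclotomic families of
root number $-1$. This extends results of Greenberg and Rohrlich from
imaginary quadratic fields to all totally imaginary fields.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
A $p$-adic $L$-function in several variables can be nonzero and still
vanish on all characters of a subextension of corank one. A root number
$-1$ causes this along the anticyclotomic extension of a CM field. We show
that for Hecke characters there is no other cause. The two cases are
distinguished by a simple geometric property: the anticyclotomic condition
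on an algebraic integer is linear, whereas the other conditions of corank
one are curved as soon as the degree exceeds two.

\subsection{Vanishing in codimension one}\label{sec:question}
Fix a prime $p$ and a number field $F$ of degree $n$. Let $\widetilde F$
be the compositum of its $\Z_p$-extensions and put
$G=\Gal(\widetilde F/F)$. Hecke characters are unitary, so that
$s=\frac12$ is the central point, and $W(\psi)$ denotes the root number of
$\psi$.

If $F$ is a CM field, we write $F^+$ for its maximal real subfield and $c$
for complex conjugation. The \emph{anticyclotomic extension} of $F$ is the
$\Z_p^{n/2}$-extension on whose Galois group $c$ acts by inversion. We
call $\psi$ \emph{conjugate self-dual} if $\psi\circ c=\ol\psi$. Such a
character has root number $\pm1$, and its central value is zero when the
root number is $-1$.

Suppose for the moment that $F$ is totally imaginary, so that $G$ has rank
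at least $n/2+1$. We say that $\psi$ has \emph{odd type} if its component
at each infinite place is $z\mapsto(z/|z|)^k$ with $k$ odd. Then
$\psi\N^{-1/2}$ is an algebraic Hecke character, its central point is
critical, and it determines a CM type of $F$. Assume that $p$ is ordinary
for this type. Katz \cite{katz} for CM fields, and Kings and Sprang
\cite{kings-sprang} in general, construct a measure interpolating the
critical values of that type. Twisting the measure by our character and
pushing it forward to $G$ gives $\cL_\psi\in\cO_{\C_p}[[G]]$ such that
\begin{equation}\label{eq:interpolation}
 \cL_\psi(\chi)=0\quad\Longleftrightarrow\quad L(\half,\psi\chi)=0
\end{equation}
for every finite-order character $\chi$ of $G$. Indeed, the other factors
in the interpolation formula are nonzero constants, Gauss sums, and Euler
factors $1-x$ with $|x|\neq1$. We use no other property of $\cL_\psi$.

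A \emph{special divisor} of $\cL_\psi$ is a divisor of the form
$\gamma-\zeta$, where $\gamma\in G\smallsetminus G^p$ and
$\zeta\in\mu_{p^\infty}$. It corresponds to the vanishing of
$L(\frac12,\psi\chi)$ for all finite-order $\chi$ with
$\chi(\gamma)=\zeta$.

\begin{question}\label{question}
Is every special divisor of $\cL_\psi$ explained by the sign of a
functional equation?
\end{question}

This is the analytic form, in codimension one, of the principle behind
Mazur's growth number conjecture \cite[\S18]{mazur}. That conjecture
predicts that an elliptic curve over $\Q$, ordinary at $p$, has bounded
rank in every non-anticyclotomic $\Z_p$-extension of an imaginary
quadratic field $K$. For curves with complex multiplication by $K$ it is
known by the work of Greenberg, Rohrlich, and Rubin; see
\cite{greenberg83,greenberg87,rohrlich-ac,rohrlich-div},
\cite[Theorems~1.7 and~1.8]{greenberg-pcms}, and the account in
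\cite{GHKL}.

In higher degree, the results known to us concern other families. For CM
fields and ordinary $p$, Hida \cite{hida} and Hsieh \cite{hsieh} determine
the $\mu$-invariant along the anticyclotomic extension under suitable
hypotheses. Rohrlich \cite{rohrlich-gl2} finds nonvanishing twists over any
number field, but allows the ramified primes to vary. For twists ramified
at a single prime of degree one, see \cite{xu} and the references there.
We know of no earlier result covering all hyperplanes, or any one
hyperplane for all totally imaginary fields. The obstacle is the unit
group. It makes the family of characters much smaller than their
conductor, and it lets many ideals of small norm lie in a single ray
class.

\subsection{Main results}
Now let $F$ be any number field, and let $F_\infty/F$ be a
$\Z_p^r$-extension with Galois group $\Gamma$. For
$\lambda\in\Hom(\Gamma,\Z_p)$ and $\nu\geq1$, put
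\[
 \chi_{\lambda,\nu}(\gamma)=\exp\bigl(2\pi i\,\lambda(\gamma)/p^\nu\bigr).
\]
Every finite-order character of $\Gamma$ has this form. Our hypothesis is
\begin{equation}\label{eq:H}
 \begin{gathered}
 r\geq n/2,\text{ and $F_\infty/F$ is not}\\
 \text{the anticyclotomic extension of a CM field.}
 \end{gathered}\tag{H}
\end{equation}

\begin{thm}[Nonvanishing in half the degree]\label{thm:main}
Assume \eqref{eq:H}, and let $\psi$ be a Hecke character of $F$. Let $U$
be a nonempty open subset of $\Hom(\Gamma,\Z_p)$. For every sufficiently
large $\nu$, there is a $\lambda\in U$ such that
\[
 L(\half,\psi\chi_{\lambda,\nu})\neq0.
\]
\end{thm}

There is no condition on $p$ or on the conductor or infinity type of
$\psi$, and Leopoldt's conjecture is not assumed. Over a totally imaginary
field, the theorem applies to every non-anticyclotomic subextension of
$\widetilde F$ of corank at most one.

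The excluded extension behaves as the root number predicts. The next
statement completes the answer to Question~\ref{question}. For $n=2$ and
self-dual $\psi$ it goes back to \cite{rohrlich-ac}, and for ordinary $p$
it overlaps with \cite{hida,hsieh}.

\begin{thm}[The anticyclotomic extension]\label{thm:anticyclotomic}
Let $F_\infty$ be the anticyclotomic extension of a CM field $F$, and let
$\psi$ have odd type. Let $\lambda_0\in\Hom(\Gamma,\Z_p)$ be nonzero on
every inertia group above $p$, and let $U$ be a neighborhood of
$\lambda_0$. For every sufficiently large $\nu$, at least one of the
following holds.
\begin{enumerate}
\item There is a $\lambda\in U$ with
$L(\frac12,\psi\chi_{\lambda,\nu})\neq0$.
\item The character $\psi$ is conjugate self-dual and
$W(\psi\chi_{\lambda_0,\nu})=-1$.
\end{enumerate}
\end{thm}

\begin{thm}[Special divisors]\label{thm:divisors}
Let $F$ be totally imaginary, let $\psi$ have odd type, and let $p$ be
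ordinary for its CM type. Let $\gamma\in G\smallsetminus G^p$, and let
$\chi_0$ be a finite-order character of $G$ with $\chi_0(\gamma)=\zeta$.
Then $\gamma-\zeta$ divides $\cL_\psi$ if and only if
\begin{enumerate}
\item $F$ is a CM field and the fixed field of $\gamma$ is its
anticyclotomic extension, and
\item $\psi\chi_0$ is conjugate self-dual and $W(\psi\chi_0)=-1$.
\end{enumerate}
In particular, $\cL_\psi$ has no special divisor if $F$ is not a CM field.
\end{thm}

\begin{cor}\label{cor:elliptic}
Let $E/F$ be an elliptic curve with complex multiplication by an imaginary
quadratic field $K\subset F$ in which $p$ splits. If $F_\infty/F$
satisfies \eqref{eq:H}, then $L(E/F,\chi,1)\neq0$ for infinitely many
finite-order characters $\chi$ of $\Gamma$.
\end{cor}

\begin{remark}
Our method needs $r\geq n/2$. It does not reach the cyclotomic
$\Z_p$-extension of a field of degree greater than two. The results are
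statements about $L$-values; we prove no bound for Mordell--Weil ranks,
and nothing about Mazur's conjecture for curves without complex
multiplication.
\end{remark}

\subsection{Proof strategy and organization}
As in \cite{rohrlich-ac,rohrlich-cyc}, we average an approximate
functional equation over a family of characters. The average retains only
those ideals whose generators lie near a fiber of a $p$-adic logarithm
map. When $r=n/2$, the fibers have dimension $n/2$, and the obvious count
gives $O(X^{1/2})$ such ideals of norm at most $X$. This just fails to
isolate a main term.

Section~\ref{sec:units} shows that the fibers are curved. The tangent
space at $1$ contains the logarithms of all global units. If the fiber
were flat, this space would be an algebra, and it would contain the field
generated by a power of the unit group. That leaves only the
anticyclotomic case and one elementary case in degree two.
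Section~\ref{sec:counting} converts curvature into a power saving by a
$p$-adic form of the determinant method of Bombieri and Pila
\cite{bombieri-pila}; see also \cite{heath-brown}.

Section~\ref{sec:moment} proves Theorem~\ref{thm:main}. The stability of
local root numbers confines the dual sum to fibers of the same map, to
half the precision, so one counting estimate controls both sums.
Section~\ref{sec:anticyclotomic} treats the flat case by Rohrlich's
method, with an auxiliary twist of the kind used in
\cite{luo-ramakrishnan}. Section~\ref{sec:divisors} deduces the statements
about $p$-adic $L$-functions.

\section{Logarithmic coordinates and global units}\label{sec:units}
We first describe the characters of $\Gamma$ in terms of the $p$-adic
logarithm. We then derive from \eqref{eq:H} the two nondegeneracy
statements needed later. Throughout, $\cO$ is the ring of integers of $F$
and $v$ is the valuation on $\Q_p$ with $v(p)=1$.

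\subsection{Characters of $\Gamma$}
Let $P$ be the set of primes that ramify in $F_\infty$. They all lie above
$p$. Put
\[
 F_p=F\otimes\Q_p,\qquad F_P=\prod_{\gp\in P}F_\gp,\qquad
 \cO_P=\prod_{\gp\in P}\cO_\gp.
\]
We regard $F_P$ as a direct factor of $F_p$ and write $\Tr$ for the trace
to $\Q_p$. For an ideal $\ga$ prime to $P$, let $[\ga]\in\Gamma$ be its
Artin symbol. Normalize the reciprocity map $\rec$ so that a uniformizer
at an unramified prime $\gl$ maps to $[\gl]$. Since $\Gamma$ is
torsion-free, $\rec$ is trivial at the infinite places.

For $\lambda\in\Hom(\Gamma,\Z_p)$, there is a unique $\theta\in F_P$ with
\begin{equation}\label{eq:theta}
 \lambda(\rec u)=-\Tr(\theta\log u)\qquad(u\in\cO_P^\times).
\end{equation}
The inertia groups generate an open subgroup of $\Gamma$, so $\theta$
determines $\lambda$. We write $\lambda=\lambda_\theta$ and identify
$\Hom(\Gamma,\Z_p)$ with a lattice $\Theta\subset F_P$ of rank $r$. Global
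reciprocity gives
\begin{equation}\label{eq:principal}
 \lambda_\theta([(\alpha)])=\Tr(\theta\log\alpha)
 \qquad(\alpha\in F^\times\text{ prime to }P).
\end{equation}
Put
\[
 \cV=\Theta\otimes\Q_p,\qquad
 S=\{z\in F_P:\Tr(\theta z)=0\text{ for all }\theta\in\cV\}.
\]
By \eqref{eq:principal}, $\log u\in S$ for every $u\in\cO^\times$. By the
definition of $P$, the projection of $\cV$ to $F_\gp$ is nonzero for each
$\gp\in P$. Thus $\Theta\cap F_P^\times$ is open and dense in $\Theta$.

The subspace $\cV$ determines $F_\infty$. If $F$ is a CM field, the
anticyclotomic extension corresponds to
$\cV=F_p^-:=\{\theta\in F_p:\ol\theta=-\theta\}$.

\subsection{Nondegeneracy}
\begin{lemma}\label{lem:curved}
Assume \eqref{eq:H} and $r=n/2$. Then either there is a $z\in S$ with
$z^2\notin S$, or $F$ is imaginary quadratic and $P$ consists of one split
prime.
\end{lemma}

\begin{proof}
Suppose that $S$ is closed under squaring. It is then closed under
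multiplication.

Assume first that $F$ has a unit of infinite order. Let $F'$ be the
inverse image of $S$ in $F$. It is a $\Q$-subspace closed under
multiplication. For a suitable $w\geq1$ and all $u\in\cO^\times$,
\[
 u^w-1=\sum_{j\geq1}\frac{(w\log u)^j}{j!}\in S.
\]
Hence $F'\neq0$, so $F'$ is a subfield, and it contains $(\cO^\times)^w$.
Thus $F'$ and $F$ have the same unit rank. By Dirichlet's unit theorem,
either $F'=F$, or $F$ is a CM field and $F'=F^+$. In the first case
$S=F_P$, since $F$ is dense in $F_P$, and this contradicts $r\geq1$. In
the second case $\cV$ is orthogonal to $F^+$, so $\cV\subset F_p^-$. The
dimensions agree, which contradicts \eqref{eq:H}.

It remains to treat an imaginary quadratic field, with $r=1$. If
$F_P\neq F_p$, then $P$ consists of one split prime. Otherwise $S$ is a
line in the reduced algebra $F_p$ that is closed under multiplication, so
it is spanned by an idempotent. If the idempotent is $1$, then
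$\cV=F_p^-$, which is excluded. If it is not, then $S=F_\gp$ for some
$\gp\in P$. The projection of $\cV$ to $F_\gp$ is then zero, a
contradiction.
\end{proof}

\begin{lemma}\label{lem:hessian}
Assume \eqref{eq:H}. Every nonempty open subset $U$ of $\Theta$ contains
an element $\theta_0\in F_P^\times$ such that
\begin{equation}\label{eq:hessian}
 \Tr(\theta_1\theta_2/\theta_0)\neq0
 \qquad\text{for some }\theta_1,\theta_2\in\Theta.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $U\subset F_P^\times$. If the assertion fails, then
$\theta^{-1}\cV\subset S$ for every $\theta\in U$. Since
$\dim S\leq n-r\leq r$, we obtain $F_P=F_p$, $r=n/2$, and
$S=\theta^{-1}\cV$ for every $\theta\in U$. For $\theta,\theta'\in U$ it
follows that
\[
 (\theta'/\theta)\,S=(\theta'/\theta)\,\theta'^{-1}\cV=S.
\]
With $\theta$ fixed, the elements $\theta'/\theta$ span $S$. Hence $S$ is
closed under multiplication. As $F_P=F_p$, this contradicts
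Lemma~\ref{lem:curved}.
\end{proof}

\section{Ideals of small norm}\label{sec:counting}
This section bounds the number of ideals of small norm whose Artin symbols
lie in a given coset of $\Gamma^{p^\nu}$. We begin with a plane curve and
reduce the general case to it by slicing. The estimates are uniform in the
coset.

\subsection{Integer points near a plane curve}
Write $g[a_1,a_2,a_3]$ for the second divided difference of a function
$g$.

\begin{lemma}\label{lem:plane}
Let $c_0\geq1$, let $D\subset\Z_p$, and let $g:D\to\Q_p$ satisfy
\[
 -c_0\leq v\bigl(g[a_1,a_2,a_3]\bigr)\leq c_0
\]
for all distinct $a_1,a_2,a_3\in D$. If $R\geq1$ and
$R^{10/7}\leq p^{\nu+c_0}$, then the number of pairs $(a,b)\in\Z^2$ with
\[
 a\in D,\qquad |a|,|b|\leq R,\qquad v(b-g(a))\geq\nu
\]
is $O(R^{39/40})$. The implied constant depends only on $p$ and $c_0$.
\end{lemma}

\begin{proof}
We may assume that $R$ is large in terms of $p$ and $c_0$. Then
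$p^\nu>2R$, so $a$ determines $b$. Let $j$ and $i$ be the least integers
with $p^{3j-c_0}>8R^2$ and $p^i\geq R^{1/40}$. Since
$\frac43+\frac3{40}<\frac{10}7$, we have
\begin{equation}\label{eq:precision}
 2j+3i+c_0<\nu.
\end{equation}

Suppose that there are three solutions $(a_t,b_t)$ whose first coordinates
are congruent modulo $p^j$ and pairwise incongruent modulo $p^{j+i}$. The
integer
\[
 \Delta=(a_2-a_1)(b_3-b_1)-(a_3-a_1)(b_2-b_1)
\]
satisfies $|\Delta|\leq8R^2$. Replacing each $b_t$ by $g(a_t)$ changes
$\Delta$ by an element of valuation at least $\nu+j$, and gives
\[
 (a_2-a_1)(a_3-a_1)(a_3-a_2)\,g[a_1,a_2,a_3].
\]
The valuation of this product lies between $3j-c_0$ and $3j+3i+c_0$. By
\eqref{eq:precision}, $\Delta$ has the same valuation. Thus $\Delta$ is a
nonzero multiple of $p^{3j-c_0}$, contrary to the choice of $j$.

In each class modulo $p^j$, the first coordinates therefore occupy at most
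two classes modulo $p^{j+i}$. The number of solutions is at most
\[
 2p^j\bigl(2R/p^{j+i}+1\bigr)\ll R^{39/40}+R^{2/3}.\qedhere
\]
\end{proof}

\subsection{Fibers of the logarithm}
Choose a basis $\eta_1,\dots,\eta_r$ of $\Theta$ and put
\[
 \Omega=\cO_P^\times\times\prod_{\gp\mid p,\ \gp\notin P}\cO_\gp,\qquad
 \ell:\Omega\longrightarrow\Z_p^r,\quad
 \ell(x)=\bigl(\Tr(\eta_i\log x_P)\bigr)_i.
\]
The set $\Omega$ is compact and open in $\cO\otimes\Z_p$. The map $\ell$
is an analytic submersion, and the kernel of its differential at $x$ is
\[
 T_x=x_PS\oplus\prod_{\gp\mid p,\ \gp\notin P}F_\gp.
\]
This space has dimension $m:=n-r$. For $\alpha\in F$, let $\|\alpha\|$ be
the largest of its archimedean absolute values.

\begin{prop}\label{prop:elements}
Assume \eqref{eq:H} and fix $C\geq1$. For all $\nu\geq1$, $y\in\Z_p^r$,
and $1\leq R\leq Cp^{7\nu/10}$,
\[
 \#\{\alpha\in\cO\cap\Omega:\|\alpha\|\leq R,\
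       \ell(\alpha)\equiv y\bmod p^\nu\}\ll R^{n/2-1/40}.
\]
The implied constant is independent of $\nu$, $y$, and $R$.
\end{prop}

\begin{proof}
We may assume that $R$ is large. Suppose first that $F$ is imaginary
quadratic and $P=\{\gp\}$ with $\gp$ split. The congruence places $\alpha$
in a bounded number of classes modulo $\gp^\nu$. Each class contains
$O(1+R^2/p^\nu)=O(R^{4/7})$ elements with $\|\alpha\|\leq R$, which is
enough. We exclude this case from now on.

By compactness, it suffices to count in a sufficiently small neighborhood
of each point $x^0\in\Omega$. Choose a $\Z$-basis of $\cO$, and write the
resulting coordinates as $x=(a,b)\in\Z_p^m\times\Z_p^r$. We order the
basis so that $T_{x^0}$ projects isomorphically onto the first factor. By
the inverse function theorem, $x\mapsto(a,\ell(x))$ maps a neighborhood of
$x^0$ bijectively onto a polydisc, and on that neighborhood
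\[
 b=f(a,\ell(x))
\]
for a convergent power series $f$ with $r$ components. If the neighborhood
contains a solution, we may replace $y$ by the value of $\ell$ at that
solution. Since $f$ is Lipschitz, every solution $\alpha=(a,b)$ in the
neighborhood satisfies
\begin{equation}\label{eq:graph}
 b\equiv f(a,y)\pmod{p^{\nu-c_1}},
\end{equation}
with $c_1$ independent of $\nu$ and $y$. The coordinates of $\alpha$ are
integers of size $O(R)$. Hence $a$ determines $b$, and there are $O(R^m)$
solutions. If $r>n/2$, then $m\leq(n-1)/2$ and we are done.

Now let $r=m=n/2$. Lemma~\ref{lem:curved} provides $z\in S$ with
$z^2\notin S$. The curve $t\mapsto x^0\exp(tz)$ lies in a fiber of $\ell$,
and its second derivative at $t=0$ is $x^0z^2\notin T_{x^0}$. The space
$T_{x^0}$ is the graph of the first derivative of $f$ in the variables
$a$. Differentiating $b=f(a,\ell(x^0))$ twice along the curve therefore
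shows that some component $g$ of $f$ has nonzero Hessian in $a$ at the
point corresponding to $x^0$.

A nonzero quadratic form on $\Q_p^m$ is nonzero at some primitive vector
of $\Z^m$. After changing the coordinates $a$ by an element of
$\mathrm{GL}_m(\Z)$, we may thus assume that
$\partial^2g/\partial a_1^2\neq0$ at that point. The second divided
difference of $g$ in $a_1$ is an analytic function of its three arguments
and of $a_2,\dots,a_m,y$. On the diagonal it equals
$\frac12\partial^2g/\partial a_1^2$. After shrinking the polydisc, its
valuation is constant.

Fix $a_2,\dots,a_m$, for which there are $O(R^{m-1})$ choices. By
\eqref{eq:graph}, Lemma~\ref{lem:plane} applies to $a_1$ and the
coordinate of $b$ corresponding to $g$. It leaves $O(R^{39/40})$ choices
of $a_1$, and the proposition follows.
\end{proof}

\begin{cor}\label{cor:ideals}
Assume \eqref{eq:H} and put $\delta=1/(40n)$. Uniformly in
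$\gamma\in\Gamma$, $\nu\geq1$, and $X\geq1$,
\begin{equation}\label{eq:tail}
 \sum_{\substack{X<\N\ga\leq p^{7n\nu/10}\\
                 [\ga]\in\gamma\Gamma^{p^\nu}}}
 \N\ga^{-1/2}\ll X^{-\delta},
\end{equation}
where $\ga$ runs over integral ideals prime to $P$.
\end{cor}

\begin{proof}
Fix integral ideals $\gb_1,\dots,\gb_h$ prime to $p$ representing the
class group. For each $\ga$, there is a $j$ with $\ga\gb_j=(\alpha)$.
Multiplying $\alpha$ by a unit, we may assume that
$\|\alpha\|\ll\N\ga^{1/n}$. By \eqref{eq:principal}, the coset of $[\ga]$
and the index $j$ determine $\ell(\alpha)$ modulo $p^\nu$.
Proposition~\ref{prop:elements} shows that the coset contains
$O(X_1^{1/2-\delta})$ ideals of norm at most $X_1$, for every
$1\leq X_1\leq p^{7n\nu/10}$. A dyadic decomposition gives
\eqref{eq:tail}.
\end{proof}

\section{Root numbers and the first moment}\label{sec:moment}
We now fix a Hecke character $\psi$ and prove Theorem~\ref{thm:main}. We
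first set up the family of twists, then determine how the root number
varies in it, and finally evaluate a mollified first moment. The first two
subsections do not use \eqref{eq:H}, except where stated.

\subsection{The approximate functional equation}\label{sec:afe}
Fix $\theta_0\in\Theta\cap F_P^\times$ and a ball
\[
 B=\theta_0+p^k\Theta.
\]
We take $k$ so large that, for $\theta\in B$, the quotient
$\theta/\theta_0$ belongs to $\cO_P^\times$ and is killed by $\psi_\gp$
for every $\gp\in P$. Give $B$ the Haar measure of total mass one. Put
$q=p^\nu$ and $\chi_\theta=\chi_{\lambda_\theta,\nu}$. From now on $\nu$
is large, and implied constants may depend on $F_\infty$, $\psi$, and $B$,
but not on $\nu$. Orthogonality gives
\begin{equation}\label{eq:orthogonality}
 \int_B\chi_\theta(\gamma)\,d\theta=
 \begin{cases}
 \chi_{\theta_0}(\gamma),&\gamma\in\Gamma^{p^{\nu-k}},\\
 0,&\text{otherwise}.
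 \end{cases}
\end{equation}

Let $\be_\gp(x)=\exp(2\pi i\Tr x)$ be the standard additive character of
$F_\gp$, and let $\gd_\gp$ be the different. By \eqref{eq:theta},
\begin{equation}\label{eq:local-character}
 \chi_{\theta,\gp}(u)=\be_\gp(-\theta_\gp\log u/q)
 \qquad(\gp\in P,\ u\in\cO_\gp^\times).
\end{equation}
Thus $\chi_{\theta,\gp}$ and $\psi_\gp\chi_{\theta,\gp}$ both have
conductor $q\theta_\gp^{-1}\gd_\gp^{-1}$. The conductor of
$\psi\chi_\theta$ is therefore independent of $\theta\in B$. Let $Q$ be
its norm multiplied by the absolute discriminant of $F$. Then
\[
 Q\asymp q^{[F_P:\Q_p]}\ll q^n.
\]
We extend Hecke characters by zero to ideals not prime to their
conductors. All sums below run over integral ideals prime to $P$.

The archimedean factor $L_\infty(s)$ of $\psi\chi_\theta$ is that of
$\psi$, and it has no pole for $\Re s>0$. Put
\[
 V(x)=\frac1{2\pi i}\int_{(2)}
 \frac{L_\infty(\frac12+s)}{L_\infty(\frac12)}\,e^{s^2}x^{-s}\,\frac{ds}s,
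 \qquad
 \kappa=\frac{\ol{L_\infty(\frac12)}}{L_\infty(\frac12)}.
\]
Moving the contour gives $V(x)=1+O(x^{1/4})$ and
$V(x)\ll_A(1+x)^{-A}$ for every $A>0$. The $L$-function of
$\psi\chi_\theta$ is entire. Whenever $YZ=Q$, the approximate functional
equation \cite[Theorem~5.3]{iwaniec-kowalski} reads
\begin{equation}\label{eq:afe}
 \begin{aligned}
 L(\half,\psi\chi_\theta)
 ={}&\sum_\ga\frac{\psi\chi_\theta(\ga)}{\N\ga^{1/2}}\,
       V\Bigl(\frac{\N\ga}Y\Bigr)\\
 &+\kappa\,W(\psi\chi_\theta)
   \sum_\ga\frac{\ol{\psi\chi_\theta}(\ga)}{\N\ga^{1/2}}\,
       \ol V\Bigl(\frac{\N\ga}Z\Bigr).
 \end{aligned}
\end{equation}

\subsection{Variation of the root number}
The root number is the product of the local constants
$\varepsilon(\omega)=\varepsilon(\frac12,\omega)$, formed with the
standard additive characters. We use two facts about a character $\omega$
of $F_\gl^\times$ with conductor exponent $a(\omega)$. First, if $\omega'$
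is unramified, $\varpi$ is a uniformizer, and $d_\gl$ is the exponent of
the different, then \cite[\S3.2]{tate}
\begin{equation}\label{eq:unramified-twist}
 \varepsilon(\omega\omega')
 =\omega'(\varpi)^{a(\omega)+d_\gl}\,\varepsilon(\omega).
\end{equation}
Second, let $a=a(\omega)\geq2$, and let $b\in F_\gl^\times$ satisfy
$\omega(1+x)=\be_\gl(bx)$ for all $x\in\gl^{\lceil a/2\rceil}$. If
$a(\omega')\leq\lfloor a/2\rfloor$, then Deligne's stability lemma
\cite[Lemme~4.16]{deligne} (see also \cite[\S23.8]{bushnell-henniart})
gives
\begin{equation}\label{eq:stability}
 \varepsilon(\omega\omega')=\omega'(b)^{-1}\varepsilon(\omega).
\end{equation}

\begin{lemma}\label{lem:local}
There is a constant $c_2$ with the following property. Let $\gp\in P$ and
$\theta\in B$, and let $\omega$ be $\chi_{\theta,\gp}$ or
$\psi_\gp\chi_{\theta,\gp}$. If $\omega'$ is trivial on
$1+p^{\lfloor\nu/2\rfloor-c_2}\cO_\gp$, then
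\[
 \varepsilon(\omega\omega')=\omega'(-q/\theta_\gp)\,\varepsilon(\omega).
\]
\end{lemma}

\begin{proof}
For a sufficiently large constant $c_3$, the ideal
$p^{\lceil\nu/2\rceil+c_3}\cO_\gp$ is contained in
$\gp^{\lceil a(\omega)/2\rceil}$. For $x$ in this ideal, we may also
assume that $\psi_\gp(1+x)=1$ and
$\theta_\gp(\log(1+x)-x)\in q\cO_\gp$. By \eqref{eq:local-character}, we
then have $\omega(1+x)=\be_\gp(-\theta_\gp x/q)$. Hence the element $b$ in
\eqref{eq:stability} satisfies
\[
 b+\theta_\gp/q\in p^{-\lceil\nu/2\rceil-c_3}\gd_\gp^{-1}.
\]
If $c_2$ is large enough, it follows that $-qb/\theta_\gp$ lies in
$1+p^{\lfloor\nu/2\rfloor-c_2}\cO_\gp$, and also that
$a(\omega')\leq\lfloor a(\omega)/2\rfloor$. Now apply
\eqref{eq:stability}.
\end{proof}

Put $\nu_1=\lfloor\nu/2\rfloor-c_4$. We choose the constant $c_4\geq0$ so
that every character of $\Gamma/\Gamma^{p^{\nu_1}}$ satisfies the
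condition on $\omega'$ in Lemma~\ref{lem:local} at every $\gp\in P$. For
$\gamma\in\Gamma$, set
\[
 \cK(\gamma)=\int_BW(\psi\chi_\theta)\,\ol{\chi_\theta}(\gamma)\,d\theta.
\]

\begin{prop}\label{prop:kernel}
There is a $\gamma_0\in\Gamma$, depending on $\nu$, such that, with
$\gamma_\theta=\gamma_0\rec(\theta_0/\theta)$,
\begin{equation}\label{eq:kernel-support}
 |\cK(\gamma)|\leq
 \vol\{\theta\in B:\gamma\in\gamma_\theta\Gamma^{p^{\nu_1}}\}
 \qquad(\gamma\in\Gamma).
\end{equation}
If $\theta_0$ satisfies \eqref{eq:hessian} and $k$ is sufficiently large,
then, uniformly in $\gamma$,
\begin{equation}\label{eq:kernel-size}
 \cK(\gamma)\ll q^{-1/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $\chi'$ be a character of $\Gamma/\Gamma^{p^{\nu_1}}$. We compare the
local constants of $\psi\chi_\theta\chi'$ and $\psi\chi_\theta$. They
agree at the infinite places. At a prime outside $P$, both $\chi_\theta$
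and $\chi'$ are unramified. By \eqref{eq:unramified-twist}, the ratio
there is the value of $\chi'$ at an element independent of $\theta$. The
primes in $P$ together contribute $\chi'(\rec(-q/\theta))$, by
Lemma~\ref{lem:local}. Therefore
\[
 W(\psi\chi_\theta\chi')=W(\psi\chi_\theta)\,\chi'(\gamma_\theta)
\]
for some $\gamma_0$ independent of $\theta$ and $\chi'$.

Multiplying $\chi_\theta$ by $\chi'$ amounts to translating $\theta$ by an
element of $p^{\nu-\nu_1}\Theta$, and this translation preserves $B$.
Hence
\[
 \cK(\gamma)=\int_BW(\psi\chi_\theta)\,\ol{\chi_\theta}(\gamma)\,
 \chi'(\gamma_\theta\gamma^{-1})\,d\theta.
\]
Averaging over $\chi'$ proves \eqref{eq:kernel-support}.

Let $\theta_1,\theta_2$ be as in \eqref{eq:hessian}. By \eqref{eq:theta},
the condition in \eqref{eq:kernel-support} determines
\[
 H(\theta):=\Tr\bigl(\theta_2\log(\theta/\theta_0)\bigr)
\]
modulo $p^{\nu_1}$. The derivative of $H$ at $\theta_0$ in the direction
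$\theta_1$ is $\Tr(\theta_1\theta_2/\theta_0)\neq0$. For large $k$, the
difference
\[
 v\bigl(H(\theta+tp^k\theta_1)-H(\theta)\bigr)-v(t)
\]
is thus independent of $\theta\in B$ and of nonzero $t\in\Z_p$. On each
line $\theta+\Z_pp^k\theta_1$, a fixed value of $H$ modulo $p^{\nu_1}$ is
therefore attained on a set of relative measure $O(p^{-\nu_1})$. This
gives \eqref{eq:kernel-size}.
\end{proof}

\subsection{The mollified moment}
Ideals of small norm may have trivial Artin symbol, and their
contributions could cancel the main term. We remove them with a finite
Euler product. For $z\geq2$, let $\gM$ be the product of the primes
outside $P$ of norm at most $z$, and put
\[
 M(\theta)=\sum_{\gm\mid\gM}\mu(\gm)\,
 \frac{\psi\chi_\theta(\gm)}{\N\gm^{1/2}}.
\]

\begin{prop}\label{prop:moment}
Assume \eqref{eq:H}. Suppose that $\theta_0$ satisfies \eqref{eq:hessian}
and that $k$ is sufficiently large. For fixed $z$ and $\nu\to\infty$,
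\[
 \int_BL(\half,\psi\chi_\theta)\,M(\theta)\,d\theta
 =1+O(z^{-\delta})+o(1).
\]
The constant in $O(z^{-\delta})$ is independent of $z$.
\end{prop}

\begin{proof}
Apply \eqref{eq:afe} with $Y=q^{2n/3}$, so that $Z\ll q^{n/3}$. Let $I_1$
and $I_2$ be the contributions of the two sums. By
\eqref{eq:orthogonality},
\[
 I_1=\sum_{[\ga]\in\Gamma^{p^{\nu-k}}}
 \frac{\psi\chi_{\theta_0}(\ga)}{\N\ga^{1/2}}\,w(\ga),
 \qquad
 w(\ga)=\sum_{\gm\mid(\ga,\gM)}\mu(\gm)\,
 V\Bigl(\frac{\N\ga}{Y\N\gm}\Bigr).
\]
The terms with $\N\ga>q^{0.68n}$ contribute $o(1)$, by the rapid decay of
$V$. Since $q^{0.68n}\leq p^{7n(\nu-k)/10}$ for large $\nu$,
Corollary~\ref{cor:ideals} applies to the remaining terms. Those with
$\N\ga>Y^{1/2}$ contribute $O_z(Y^{-\delta/2})$.

For $\N\ga\leq Y^{1/2}$, the weight $w(\ga)$ differs by $O_z(Y^{-1/8})$
from the indicator function of the ideals prime to $\gM$. By
\eqref{eq:tail} with $X=1$, this error contributes $O_z(Y^{-1/8})$ in
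total. Every ideal prime to $P$ and to $\gM$, other than $\cO$, has norm
greater than $z$. A further application of \eqref{eq:tail} gives
\[
 I_1=1+O(z^{-\delta})+o(1).
\]

For the dual sum, we have
\[
 |I_2|\leq\sum_{\gm\mid\gM}\sum_\ga
 \frac{|\cK([\ga][\gm]^{-1})|}{\N\ga^{1/2}}\,
 \Bigl|V\Bigl(\frac{\N\ga}Z\Bigr)\Bigr|.
\]
Fix $\gm$. The terms with $\N\ga>q^{0.34n}$ contribute $o(1)$. By
\eqref{eq:kernel-size}, those with $\N\ga\leq q^{1/2}$ contribute
$O(q^{-1/4})$. By \eqref{eq:kernel-support}, the rest is bounded by a
constant times
\[
 \int_B\ \sum_{\substack{q^{1/2}<\N\ga\leq q^{0.34n}\\
        [\ga]\in[\gm]\gamma_\theta\Gamma^{p^{\nu_1}}}}
 \N\ga^{-1/2}\,d\theta.
\]
Since $q^{0.34n}\leq p^{7n\nu_1/10}$ for large $\nu$, we may apply
Corollary~\ref{cor:ideals} with $\nu_1$ in place of $\nu$. Its uniformity
in the coset bounds the integral by $O(q^{-\delta/2})$. Thus $I_2=o(1)$.
\end{proof}

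\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\theta_0\in U$ by Lemma~\ref{lem:hessian}. Take $k$ so large that
$B\subset U$ and Proposition~\ref{prop:moment} applies. Then fix $z$ so
that the term $O(z^{-\delta})$ has absolute value at most $\frac12$. For
every large $\nu$ the integral is nonzero, so
$L(\frac12,\psi\chi_\theta)\neq0$ for some $\theta\in B$.
\end{proof}

\section{The anticyclotomic extension}\label{sec:anticyclotomic}
In this section $F$ is a CM field, $F_\infty$ is its anticyclotomic
extension, and $\psi$ has odd type. Then $P$ contains every prime above
$p$, and $\Theta$ is a lattice in $F_p^-$. The element $\lambda_0$ of
Theorem~\ref{thm:anticyclotomic} corresponds to some
$\theta_0\in\Theta\cap F_p^\times$. We keep the notation of
Section~\ref{sec:afe}, with $B\subset U$. Both sums in \eqref{eq:afe} can
now have a main term, and we separate the two by an auxiliary twist.

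\subsection{Root numbers and off-diagonal ideals}
Let $\gf$ be the prime-to-$p$ part of the conductor of $\psi$.

\begin{lemma}\label{lem:ac-root}
There is a number $w_\nu$ of absolute value one such that
\[
 W(\psi\chi_\theta)=w_\nu\,\chi_\theta(\gf)\qquad(\theta\in B).
\]
\end{lemma}

\begin{proof}
Compare the local constants of $\psi\chi_\theta$ and $\chi_\theta$. At an
infinite place their ratio is constant. At $\gl\nmid p$ it is a constant
times $\chi_\theta(\gl)^{a(\psi_\gl)}$, by \eqref{eq:unramified-twist}. At
$\gp\mid p$ it is $\psi_\gp(-q/\theta_\gp)$, by Lemma~\ref{lem:local}, and
this is independent of $\theta\in B$. Finally, the representation induced
from $\chi_\theta$ to $F^+$ is dihedral, hence realizable over the real
numbers. The root number of such an Artin representation is $1$
\cite{frohlich-queyrut}, so $W(\chi_\theta)=1$.
\end{proof}

Call an ideal $\gr$ \emph{invariant} if $\ol\gr=\gr$. If $\gr$ is
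invariant and prime to $p$, then $[\gr]=[\gr]^{-1}$, and hence $[\gr]=1$.
Every integral ideal has a unique factorization $\ga=\ga_0\gr$ into
integral ideals with $\gr$ invariant and $\ga_0$ prime to $\ol{\ga_0}$. We
call $\ga_0$ the \emph{primitive part} of $\ga$. It is determined by
$\ga/\ol\ga$.

\begin{lemma}\label{lem:off-diagonal}
Fix a fractional ideal $\gc$ prime to $p$. There is an $\epsilon>0$ such
that
\[
 \sum_{\substack{\N\ga\leq q^{n/2+\epsilon},\ \ga/\ol\ga\neq\gc/\ol\gc\\
       [\ga]\in[\gc]\Gamma^{p^{\nu-k}}}}\N\ga^{-1/2}=o(1)
 \qquad(\nu\to\infty).
\]
\end{lemma}

\begin{proof}
The conditions on $\ga$ also hold for its primitive part $\ga_0$. An
invariant ideal is the product of an ideal of $F^+$ and a squarefree
product of ramified primes. The sum over the invariant factor is therefore
$O(\log q)$. It remains to bound $\N\ga_0$ from below and to count the
ideals $\ga_0$. Below, $C$ denotes a power of $p$ that is independent of
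$\nu$ and may change from line to line.

Let $h$ be the class number, and write $(\ga_0\gc^{-1})^h=(a)$. By
\eqref{eq:principal}, we have $\log(a/\ol a)\equiv0\bmod q/C$. For a fixed
integer $w$ depending only on $F$ and $p$, it follows that
$\beta=(a/\ol a)^w$ is congruent to $1$ modulo $q/C$. We have $\beta\neq1$
because $\ga_0/\ol{\ga_0}\neq\gc/\ol\gc$. All archimedean absolute values
of $\beta$ equal $1$, and its denominator has norm $O(\N\ga_0^{hw})$.
Taking the norm of $\beta-1$ gives
\[
 \N\ga_0\gg q^{n/(hw)}.
\]

As in Corollary~\ref{cor:ideals}, write $\ga_0\gb_j=(\alpha)$ with
$\|\alpha\|\leq R$ and $R\asymp q^{1/2+\epsilon/n}$. For each $j$, the
class of $\log(\alpha/\ol\alpha)$ modulo $q/C$ is fixed. Thus
$\alpha/\ol\alpha$ lies in a bounded number of classes modulo $q/C$. If
$\alpha$ and $\alpha'$ give the same class, then
\[
 \alpha\ol{\alpha'}-\ol\alpha\alpha'
 =\alpha(\ol{\alpha'}-\ol\alpha)-\ol\alpha(\alpha'-\alpha)\in(q/C)\cO.
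\]
This element vanishes if $\|\alpha-\alpha'\|<q/(2CR)$, and in that case
$\alpha$ and $\alpha'$ come from the same ideal $\ga_0$. The region
$\|\alpha\|\leq R$ is covered by $O((R^2/q)^n)=O(q^{2\epsilon})$ sets of
diameter less than $q/(2CR)$. Hence there are $O(q^{2\epsilon})$ ideals
$\ga_0$. The sum is $O(q^{2\epsilon-n/(2hw)}\log q)$, and we may take
$\epsilon=n/(8hw)$.
\end{proof}

\subsection{The twisted moment}
Put
\[
 D(s)=\sum_\gr\psi(\gr)\N\gr^{-s},
\]
where $\gr$ runs over invariant integral ideals prime to $p$. Let $\psi_+$
be the restriction of $\psi$ to the ideles of $F^+$. Then $D(s)$ is the
product of $L(2s,\psi_+)$ and finitely many Euler factors that are
holomorphic and nonzero for $\Re s>0$. Since $\psi$ has odd type, $\psi_+$
is a totally odd character of finite order. Thus $D(s)$ is holomorphic for
$\Re s>0$, and $D_0:=D(\frac12)\neq0$.

\begin{prop}\label{prop:twisted}
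Let $\gb$ be either $\cO$ or a prime that is split over $F^+$ and does not
divide $p\gf\ol\gf$. Put $\iota=1$ if $\gf$ is invariant and $\iota=0$
otherwise. Then
\[
 \begin{aligned}
 J(\gb)&:=\N\gb^{1/2}\int_B\ol{\psi\chi_\theta}(\gb)\,
          L(\half,\psi\chi_\theta)\,d\theta\\
 &\phantom{:}=D_0+\iota\,\kappa\,w_\nu\,\ol\psi(\gb\ol\gb)\,\ol{D_0}+o(1).
 \end{aligned}
\]
\end{prop}

\begin{proof}
Use \eqref{eq:afe} with $Y=Z=Q^{1/2}\asymp q^{n/2}$. By
\eqref{eq:orthogonality}, Lemma~\ref{lem:off-diagonal} with $\gc=\gb$, and
the decay of $V$, only the ideals $\ga=\gb\gr$ with $\gr$ invariant
contribute more than $o(1)$ to the first sum. They give
\[
 \sum_\gr\frac{\psi(\gr)}{\N\gr^{1/2}}\,
 V\Bigl(\frac{\N\gb\,\N\gr}Y\Bigr)=D_0+O(Y^{-1/4}),
\]
as one sees by inserting the definition of $V$ and moving the contour to
$\Re s=-\frac14$.

In the second sum, use Lemma~\ref{lem:ac-root} and then
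Lemma~\ref{lem:off-diagonal} with $\gc=\gf\gb^{-1}$. The remaining ideals
are $\ga=\gf_0\ol\gb\gr$, where $\gf_0$ is the primitive part of $\gf$. If
$\gf$ is not invariant, then $\gf_0\neq\cO$ and $\psi$ vanishes on all of
them. Otherwise $\gf_0=\cO$ and $[\gf]=[\gb\ol\gb]=1$. The preceding
calculation then gives
$\kappa w_\nu\ol\psi(\gb\ol\gb)\ol{D_0}+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anticyclotomic}]
It suffices to show that some $J(\gb)$ is nonzero when (2) fails. Suppose
first that $\psi$ is not conjugate self-dual. If $\iota=0$, then $J(\cO)$
tends to $D_0\neq0$. If $\iota=1$, choose $\gb$ as in
Proposition~\ref{prop:twisted} with $\psi(\gb\ol\gb)\neq1$. This is
possible because $\psi\cdot(\psi\circ c)$ is a nontrivial Hecke character
and the primes split over $F^+$ have density one. Then
\[
 |J(\cO)-J(\gb)|\longrightarrow|D_0|\,|1-\psi(\gb\ol\gb)|\neq0.
\]

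Now suppose that $\psi$ is conjugate self-dual. Then $\iota=\kappa=1$, the
number $D_0$ is real, and $w_\nu=W(\psi\chi_{\theta_0})=\pm1$. Hence
$J(\cO)=(1+w_\nu)D_0+o(1)$, which is nonzero for large $\nu$ with
$w_\nu=1$.
\end{proof}

\section{Special divisors}\label{sec:divisors}
We return to a totally imaginary field $F$ and a character $\psi$ of odd
type. To pass to $p$-adic $L$-functions, we use two standard properties of
the ring $\cO_{\C_p}[[\Z_p^r]]$. It is an integral domain, and an element
that vanishes at every finite-order character is zero.

\begin{lemma}\label{lem:constant-sign}
Let $F$ be a CM field such that every prime of $F^+$ above $p$ splits in
$F$. If $\psi$ is conjugate self-dual, then $W(\psi\chi)=W(\psi)$ for
every finite-order character $\chi$ of the anticyclotomic extension.
\end{lemma}

\begin{proof}
The character $\chi$ is trivial at the infinite places. A prime of $F$
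that is not split over $F^+$ is invariant and prime to $p$, so $\chi$ is
trivial there as well. At a split pair $\gl,\ol\gl$, the local components
of $\psi\chi$ are $\omega=\psi_\gl\chi_\gl$ and $\omega^{-1}$. They
contribute $\varepsilon(\omega)\varepsilon(\omega^{-1})=\omega(-1)$. This
equals $\psi_\gl(-1)$, because $\chi$ factors through a torsion-free
group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisors}]
Put $\Gamma=G/\gamma^{\Z_p}$. This is a free $\Z_p$-module of rank at
least $n/2$. The quotient of $\cO_{\C_p}[[G]]$ by $\gamma-\zeta$ is
isomorphic to $\cO_{\C_p}[[\Gamma]]$. By \eqref{eq:interpolation},
$\gamma-\zeta$ divides $\cL_\psi$ if and only if
\begin{equation}\label{eq:all-vanish}
 L(\half,\psi\chi_0\chi)=0
 \quad\text{for every finite-order character $\chi$ of $\Gamma$.}
\end{equation}

Suppose that \eqref{eq:all-vanish} holds. Theorem~\ref{thm:main}, applied
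to $\psi\chi_0$, gives (1). Theorem~\ref{thm:anticyclotomic} then shows
that $\psi\chi_0$ is conjugate self-dual and that $W(\psi\chi_0\chi)=-1$
for some $\chi$. Since $p$ is ordinary for a CM type of $F$, every prime
of $F^+$ above $p$ splits in $F$. Lemma~\ref{lem:constant-sign} therefore
gives (2).

Conversely, assume (1) and (2). By Lemma~\ref{lem:constant-sign}, every
character $\psi\chi_0\chi$ in \eqref{eq:all-vanish} is conjugate self-dual
with root number $-1$. Its central value is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:elliptic}]
Let $\psi$ be the unitary Hecke character attached to $E/F$, so that
\[
 L(E/F,\chi,1)=L(\half,\psi\chi)\,L(\half,\ol\psi\chi).
\]
Both $\psi$ and $\ol\psi$ have odd type. Their CM types are lifted from
$K$, and they are ordinary because $p$ splits in $K$. By
Theorem~\ref{thm:main}, the images of $\cL_\psi$ and $\cL_{\ol\psi}$ in
$\cO_{\C_p}[[\Gamma]]$ are nonzero, and so is their product. Given
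finitely many characters of finite order, choose $\gamma\neq1$ in $\Gamma$
on which they are all trivial. The element
$(\gamma-1)\cL_\psi\cL_{\ol\psi}$ is nonzero at some finite-order
character $\chi$. This $\chi$ is not among the given ones, and
$L(E/F,\chi,1)\neq0$ by \eqref{eq:interpolation}.
\end{proof}

\begin{ex}
Let $F=\Q(\sqrt{-3},\sqrt[3]2)$, let $p=7$, and let $E$ be the curve
$y^2=x^3+1$. The field $F$ is totally imaginary of degree $6$ and is not a
CM field. The curve has complex multiplication by $\Q(\sqrt{-3})$, in
which $7$ splits. By Theorem~\ref{thm:divisors}, the $7$-adic $L$-function
of its Hecke character over $F$ has no special divisor. By
Corollary~\ref{cor:elliptic}, each of the uncountably many
$\Z_7^3$-extensions of $F$ has infinitely many characters $\chi$ with
$L(E/F,\chi,1)\neq0$.
\end{ex}

\end{document}
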